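\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand\NN{\mathbb{N}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\kk{\Bbbk}
\newcommand\mm{{\mathfrak m}}
\newcommand\ol[1]{\overline{#1}}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Ext{Ext}

\begin{document}

\title{Homological universality of binomial ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mesoprimary decomposition extends the combinatorics of monomial primary decomposition to binomial ideals and modules.  We show that the finiteness theorems of monomial homological algebra have no such extension, even to binomial primes.  Using modules graded by monoid modules, we encode any homogeneous integer linear system over a tensor product of free algebras in the Poincar\'e series of a projective monomial curve.  It follows that no algorithm decides whether a toric ring is Koszul, that every recursively enumerable set of primes is the set of characteristics in which some monomial curve fails to be Koszul, and that no algorithm decides whether a numerical semigroup ring has a rational Poincar\'e series.  We also realize every finitely generated module over a polynomial ring as an Ext module of a binomial quotient.
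\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

Fix a field $\kk$.  A \emph{binomial ideal} in $\kk[x_1, \ldots, x_n]$ is one generated by polynomials with at most two terms \cite{ES96}.  Such an ideal determines a congruence on $\NN^n$, and Kahle and Miller showed how to decompose the ideal using this congruence \cite{KM14}.  O'Neill carried their theory over to modules graded by \emph{monoid modules}, that is, by sets with a monoid action \cite{ONe15}.  Both papers take monomial ideals as their model.  In that model, modules lead on from primary decomposition to homological algebra.

The homological algebra of a monomial quotient $R$ is governed by finite combinatorics.  Its Ext modules over the polynomial ring are supported on coordinate subspaces.  The resolution of $\kk$ over $R$ is usually infinite, but it is linear (that is, $R$ is \emph{Koszul}) as soon as the defining monomials are quadratic \cite{Fro75}.  The Poincar\'e series of $R$ is rational \cite{Bac82} and can be computed from a finite lattice \cite{Ber06}.

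Part of this picture survives for toric rings, the coordinate rings of the irreducible pieces of binomial schemes.  Their local cohomology is combinatorial; see \cite{MY22}.  Each multigraded piece of $\Tor^R(\kk,\kk)$ is the homology of an interval in the monoid \cite{LS85}, and $R$ is Koszul exactly when all of these intervals are Cohen--Macaulay \cite{PRS98}.  However, there are infinitely many intervals to check.  Quadratic generation is not sufficient for a toric ring to be Koszul, and a quadratic Gr\"obner basis is not necessary \cite{OH99}.  There are also individual monomial curves with irrational Poincar\'e series \cite{RS98,FR00,LLR15}.

For arbitrary algebras, much worse behavior is known.  Anick encoded Diophantine equations in Hilbert series \cite{Ani85}, and the undecidability of homological questions about general graded algebras goes back to his work.  Roos constructed non-Koszul commutative algebras in six variables over which $\kk$ has a linear resolution for arbitrarily many steps \cite{Roo93}.  A toric ideal, by contrast, has no coefficients to vary, and its quotient has at most one basis element in each multidegree.  In particular, there are only finitely many quadratic toric ideals in a given number of variables, so there is no toric family like that of Roos.  This leaves room for the following problems, the first of which paraphrases a question in \cite[Section~17]{KM14}.

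\begin{prob}\label{pr:homological}
Determine to what extent monoid combinatorics controls Tor, Ext, and local cohomology for binomial quotients.
\end{prob}

\begin{prob}\label{pr:koszul}
Find a finite criterion for a toric ring to be Koszul.
\end{prob}

The first part of this paper (Sections~\ref{s:systems}--\ref{s:curves}) proves a universality theorem.  We start from any homogeneous matrix $\Phi$ with integer coefficients over a tensor product $F$ of free algebras.  From it we construct a binomial module (Definition~\ref{d:module}), and from that module a projective monomial curve whose coordinate ring $R$ satisfies
$$\frac{1}{P_R(s,t)} = H_R(-st) - \frac{s^3t^4(1+s)}{1+st} \cdot \frac{H_{\ker\Phi}(s^2t^2)}{H_F(s^2t^2)}$$
over every field (Theorem~\ref{t:main}).  Here $P$ and $H$ denote Poincar\'e and Hilbert series.  There is a parallel formula for numerical semigroup rings.  The use of trivial extensions of tensor products of square-zero rings comes from L\"ofwall and Roos \cite{LR80}.  The two new steps are to make the module finely graded without changing the solutions of $\Phi$ (Theorem~\ref{t:module}), and to pass from the resulting Artinian ring to a domain with exact control of its Poincar\'e series (Theorem~\ref{t:curve}).

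The second part (Sections~\ref{s:koszul}--\ref{s:poincare}) draws the consequences.  Problem~\ref{pr:koszul} has no solution: over any fixed field, the Koszul property is undecidable for projective monomial curves (Corollary~\ref{c:undecidable}).  We determine exactly how the Koszul property of a toric ring can depend on the characteristic (Corollary~\ref{c:char}).  The Hilbert series of any finitely presented graded ring generated in degree one can be read off from the Poincar\'e series of a numerical semigroup ring (Theorem~\ref{t:hilbert}), and the rationality of such Poincar\'e series is undecidable (Corollary~\ref{c:rational}).

Finally, Section~\ref{s:finite} turns to resolutions over the polynomial ring.  There too, binomial quotients are unconstrained: every finitely generated module occurs among their Ext modules, and every affine variety occurs as a non-Cohen--Macaulay locus (Theorem~\ref{t:ext}).  Any formula answering Problem~\ref{pr:homological} must accommodate all of these examples.

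\subsection*{Notation}

Throughout, $\kk$ is an arbitrary field, and every construction in Sections~\ref{s:systems}--\ref{s:poincare} is effective and independent of $\kk$.  We write $H_M(z)$ for the Hilbert series of a graded vector space $M$.  For a graded module $M$ over a standard graded algebra $R$, we set
$$P^R_M(s,t) = \sum_{i,j} \dim_\kk \Tor^R_i(M,\kk)_j \, s^i t^j \qquad \text{and} \qquad P_R = P^R_\kk.$$
For a local ring, $P_R(s)$ is the analogous series in one variable.  Given a finite set $C \subset \NN$, let $R_C$ be the algebra of the submonoid of $\NN^2$ generated by $\{(1,c) : c \in C\}$, graded by the first coordinate.  This is the coordinate ring of a projective monomial curve.

\section{Poincar\'e series and linear systems}\label{s:systems}

In this section, we introduce the linear systems to be encoded (Definition~\ref{d:system}) and put them in a normal form (Lemma~\ref{l:elementary}).  We begin by listing the standard results used in the paper.

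\begin{prop}\label{p:standard}
Let $R$ and $R'$ be standard graded commutative $\kk$-algebras.
\begin{enumerate}
\item
$R$ is Koszul if and only if $P_R$ is a power series in $st$, and in that case $1/P_R = H_R(-st)$ \cite[Chapter~2]{PP05}.

\item
If $x \in R_1$ is a nonzerodivisor, then $P_R = (1+st)P_{R/x}$.  Likewise $P_R = (1+s)P_{R/x}$ for a nonzerodivisor $x \in \mm \setminus \mm^2$ of a local ring $(R,\mm)$ \cite[Section~3.3]{Avr98}.

\item
If $M$ is a finitely generated $R$-module generated in degree $0$, then the trivial extension $R \ltimes M(-1)$ has Poincar\'e series $P_R/(1 - stP^R_M)$ \cite{Gul72}.

\item
The two projections identify $\Ext_{R \times_\kk R'}(\kk,\kk)$ with the free product of the algebras $\Ext_R(\kk,\kk)$ and $\Ext_{R'}(\kk,\kk)$.  Hence $1/P_{R \times_\kk R'} = 1/P_R + 1/P_{R'} - 1$ \cite[Chapter~3]{PP05}.

\item
Suppose $R$ is Koszul, with variables $\ell \in Y$.  Then $A = \Ext_R(\kk,\kk)$ is the quadratic dual of $R$, generated by the dual variables, which we again call $\ell$.  For a graded module $M$ of finite length, $\Ext_R(M,\kk)$ is the cohomology of $M^* \otimes A$ with differential $\varphi \otimes \alpha \mapsto \sum_\ell \varphi\ell \otimes \ell\alpha$.  Here $M_j^* \otimes A_i$ has homological degree $i$ and internal degree $i+j$ \cite[Chapter~2]{PP05}.

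\item
Suppose $\mathcal F$ is a family of ideals of $R$ generated by linear forms, containing $0$ and the graded maximal ideal.  If each nonzero $I \in \mathcal F$ properly contains some $I' \in \mathcal F$ with $I/I'$ cyclic and $I' : I \in \mathcal F$, then $R$ is Koszul \cite{CTV01}.
\end{enumerate}
\end{prop}

\begin{defn}\label{d:system}
An \emph{alphabet} is a nonempty finite set $X$ of \emph{letters}, partitioned into \emph{blocks} $X_1, \ldots, X_c$.  Set
$$F = F_X = \kk\langle X_1 \rangle \otimes \cdots \otimes \kk\langle X_c \rangle,$$
with each letter in degree $1$.  A \emph{monomial} of $F$ is a tuple of words, one for each block.
\begin{enumerate}
\item
A \emph{system} over $X$ is a map $\Phi : \bigoplus_j F(-d_j) \to \bigoplus_i F(-d'_i)$ between free modules of finite rank, with all $d_j, d'_i \ge 0$, given by left multiplication by a matrix whose entry $\Phi_{ij}$ is an integer combination of monomials of degree $d_j - d'_i$.

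\item
An \emph{elementary system} over $X$ is a finite list of equations in unknowns $\delta_1, \ldots, \delta_n \in F$, each of one of the forms
$$\text{(I)} \quad \sum_{a \in X'} a\,\delta_{j(a)} = 0 \quad (\emptyset \ne X' \subset X), \qquad\qquad \text{(II)} \quad \delta_{j_1} + \delta_{j_2} + \delta_{j_3} = 0.$$
We require that the unknowns in each equation be distinct, and that every unknown occur in some equation.

\item
The \emph{defect} of a system is the power series $\chi_\Phi(z) = H_{\ker \Phi}(z)/H_F(z)$.  The defect of an elementary system is defined in the same way from its graded space of solutions in $F^n$.
\end{enumerate}
\end{defn}

A system is specified by integers, but its defect depends on $\kk$.  The next lemma is a graded form of Higman's linearization trick.

\begin{lemma}\label{l:elementary}
From any system one can construct an elementary system with the same defect over every field.
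\end{lemma}

\begin{proof}
Let $\Phi$ be a system over $X$, with entries $\Phi_{ij} = \sum_w c_{ijw}w$.  Adjoin a new block $\{h\}$, so that $F$ becomes $F[h]$.  Take an unknown $\delta_{j,w}$ for each column $j$ and each monomial $w \in F$ of degree $|w| \le d_j$, and impose
\begin{equation}\label{eq:linearize}
h\,\delta_{j,aw} = a\,\delta_{j,w} \quad (a \in X,\ |w| < d_j), \qquad\quad \sum_{j,w} c_{ijw}\,\delta_{j,w} = 0 \quad (\text{all } i).
\end{equation}
The first family of equations implies $h^{|w|}\delta_{j,w} = w\delta_{j,1}$.  Taking $|w| = d_j$ shows that $h^{d_j}$ divides $\delta_{j,1}$.  The solutions of the first family are therefore exactly
$$\delta_{j,w} = h^{d_j - |w|}\,w\,\delta_j, \qquad \delta_j \in F[h].$$
The second family then reads $h^{d'_i}\sum_j \Phi_{ij}\delta_j = 0$.  So the graded solution space of \eqref{eq:linearize} is $(\ker\Phi) \otimes \kk[h]$, and dividing its Hilbert series by that of $F[h]$ gives $\chi_\Phi$.

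It remains to rewrite \eqref{eq:linearize} using auxiliary unknowns whose values are determined by the old ones.  Introduce an unknown $\delta_0$ with $h\delta_0 = 0$.  An equation $\delta + \delta' + \delta_0 = 0$ with $\delta'$ new produces the negative of $\delta$, and doing this twice produces a copy of $\delta$.  An equation $\delta + \delta' + \delta'' = 0$ with $\delta''$ new, followed by a negation, produces a sum.  Thus any integer combination of unknowns is the value of a new unknown $\delta$, and its vanishing is expressed by $h\delta = 0$.  Each equation of the first family has type (I) once $\delta_{j,aw}$ is replaced by its negative.  Finally, producing the negative of every original unknown ensures that each one occurs in some equation.
\end{proof}

\section{From linear systems to binomial modules}\label{s:modules}

In this section, we convert an elementary system into a binomial module (Definition~\ref{d:module}), and then into an Artinian monomial quotient of a toric ring (Theorem~\ref{t:module}).  The difficulty is that distinct basis elements must have distinct multidegrees, whereas a typical system admits no grading that distinguishes its letters, its unknowns, or its equations.  We replace each letter by a word of length two, all of these words having the same multidegree, and we tag the unknowns and equations with letters of their own.

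\begin{defn}\label{d:truncation}
Let $G$ be a free abelian group of finite rank with a homomorphism $\deg : G \to \ZZ$.  For $W \subset G$, write $W_j$ for its set of elements of degree $j$.  A finite set $W$ with $W_1 \ne \emptyset$ is a \emph{truncation} if it lies in the monoid $Q$ generated by $W_1$ and $Q \setminus W$ is an ideal of $Q$.  We write $\kk[W]$ for the quotient of $\kk[Q]$ by the span of $Q \setminus W$.
\end{defn}

For the rest of the section, fix an elementary system over $X$ with defect $\chi$.  An \emph{occurrence} is a pair $o = (e,j)$ such that $\delta_j$ appears in the equation $e$.

\begin{defn}\label{d:alphabet}
Let $Y$ be the alphabet with the following blocks:
\begin{itemize}
\item a block $\{a', a'' : a \in X_i\}$ for each block $X_i$ of $X$;
\item a block $\{q_j\}$ for each unknown $\delta_j$;
\item a block $\{r_e\}$ for each equation $e$ of type (I); and
\item blocks $\{r_{e,1}\}$, $\{r_{e,2}\}$, $\{r_{e,3}\}$ for each equation $e$ of type (II).
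\end{itemize}
Attach three letters to each occurrence $o = (e,j)$ by
$$(c_o, p_o, b_o) = \begin{cases}
(a',\ r_e,\ a'') & \text{if $e$ has type (I) and } j = j(a), \\
(r_{e,i},\ r_{e,i+1},\ r_{e,i+2}) & \text{if $e$ has type (II) and } j = j_i,
\end{cases}$$
reading the second index modulo $3$.  Set
\begin{align*}
B &= \kk[Y]/\langle \ell\ell' : \ell, \ell' \text{ in the same block, possibly equal} \rangle, \\
A &= \kk\langle Y \rangle/\langle \ell\ell' + \ell'\ell : \ell, \ell' \text{ in different blocks} \rangle.
\end{align*}
\end{defn}

The algebra $B$ has quadratic monomial relations, so it is Koszul \cite{Fro75}, and $A$ is its quadratic dual.  The tuples of words, one for each block, form a basis of $A$ and multiply by concatenation up to sign.  Left multiplication by a word is therefore injective.  Moreover, if $\{q\}$ is a block and $w$ is a word not involving $q$, then $w\alpha \in qA$ implies $\alpha \in qA$.

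\begin{defn}\label{d:tagged}
Let $G$ be the quotient of $\ZZ^Y$ by the relations $a' + a'' = b' + b''$ for $a, b \in X$.  The \emph{tagged system} has unknowns $\alpha_j, \beta_o, \gamma_o \in A$, where $o = (e,j)$ ranges over the occurrences.  These unknowns carry the respective \emph{labels}
$$2q_j, \qquad q_j + p_o, \qquad p_o + b_o$$
in $G$.  The equations of the tagged system, with their labels, are
\begin{align}
p_o\alpha_j + q_j\beta_o &= 0, && \text{label } 2q_j + p_o, \label{eq:tag1} \\
b_o\beta_o + q_j\gamma_o &= 0, && \text{label } q_j + p_o + b_o, \label{eq:tag2} \\
\textstyle\sum_{o \text{ in } e} c_o\gamma_o &= 0, && \text{label } c_o + p_o + b_o. \label{eq:tag3}
\end{align}
There is one equation \eqref{eq:tag3} for each $e$, and its label does not depend on the choice of $o$ in $e$.  Let $U$ be the set of labels of unknowns and $V$ the set of labels of equations.
\end{defn}

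The group $G$ is free.  A basis consists of the letters $a'$, the common value of $a' + a''$, and the letters in singleton blocks.

\begin{lemma}\label{l:solve}
The solution space of the tagged system has Hilbert series $z^2\chi(z^2)H_A(z)$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:tag1} forces $\alpha_j = q_j\eta_j$ for a unique $\eta_j \in A$, and then says $\beta_o = p_o\eta_j$.  Equation \eqref{eq:tag2} forces $\eta_j = q_j\delta_j$ for a unique $\delta_j \in A$, and then says $\gamma_o = -b_op_o\delta_j$.  So the solutions of \eqref{eq:tag1} and \eqref{eq:tag2} are
$$\alpha_j = q_j^2\delta_j, \qquad \beta_o = p_oq_j\delta_j, \qquad \gamma_o = p_ob_o\delta_j,$$
with the $\delta_j \in A$ arbitrary.  According to the type of $e$, equation \eqref{eq:tag3} becomes
$$-r_e\sum_{a \in X'} a'a''\delta_{j(a)} = 0 \qquad \text{or} \qquad r_{e,1}r_{e,2}r_{e,3}\,(\delta_{j_1} + \delta_{j_2} + \delta_{j_3}) = 0,$$
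the latter because cyclic permutations of three letters are even.  After cancelling the prefixes, we are left with the original system, with $a'a''$ in place of each letter $a$.

The word $a'a''$ commutes with all letters from other blocks, so $a \mapsto a'a''$ defines an algebra homomorphism $F \to A$ that doubles degrees.  Every word in the block $\{a', a'' : a \in X_i\}$ factors uniquely as a product of words $a'a''$ followed by a word that does not begin with one of them.  Hence $A \cong F \otimes D$ as a left $F$-module, where $D$ is a graded vector space with $H_D(z) = H_A(z)/H_F(z^2)$.  If $K$ is the solution space of the original system, then the tuples $(\delta_j)$ above form the space $K \otimes D$, whose Hilbert series is $\chi(z^2)H_A(z)$.  The two-letter tags contribute the factor $z^2$.
\end{proof}

The tagged system can be recovered from its labels alone.

\begin{lemma}\label{l:labels}
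Distinct unknowns have distinct labels, and so do distinct equations.  Writing $\xi_u$ for the unknown with label $u$, the equation with label $g$ is
$$\sum_{\ell \in Y,\ g - \ell \in U} \ell\,\xi_{g - \ell} = 0.$$
\end{lemma}

\begin{proof}
Two multisets of letters with the same sum in $G$ differ by $\sum_a n_a(a' + a'')$ for some integers $n_a$ with $\sum_a n_a = 0$.  This gives the following observation.
\begin{itemize}
\item[$(*)$] A multiset of letters that contains no pair $\{a', a''\}$ is determined by its sum.
\end{itemize}
Observation $(*)$ applies to every label except that of \eqref{eq:tag3} for $e$ of type (I).  The expressions of that label as a sum of letters are exactly $r_e + a' + a''$ for $a \in X$.  The letter $p_o$ determines $e$, and within $e$ the occurrence $o$ is determined by $q_j$, and also by the pair $\{p_o, b_o\}$.  The labels are therefore distinct.

If $g - \ell \in U$, then $\ell$ belongs to an expression of $g$ as a sum of three letters, so we need only try deleting each letter from each expression.  In \eqref{eq:tag1}, and in \eqref{eq:tag3} for type (II), every deletion gives one of the displayed terms.  In \eqref{eq:tag2}, the one further candidate is $q_j + b_o$.  It could only be the label of some $\beta_{o'}$ with $o' = (e',j)$ and $p_{o'} = b_o$.  This forces $e$ to have type (II) and $e' = e$, hence $o' = o$, contradicting $p_o \ne b_o$.  In \eqref{eq:tag3} for type (I), neither $a' + a''$ nor $r_e + a'$ is a label, while $r_e + a''$ is a label exactly when $a$ appears in $e$.
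\end{proof}

\begin{defn}\label{d:module}
Let $\NN^Y$ act on $T = V \cup U \cup \{\infty\}$ by setting $\ell \cdot g = g - \ell$ when $g \in V$ and $g - \ell \in U$, and $\ell \cdot g = \infty$ otherwise.  Let $M$ be the $\kk[Y]$-module with basis $\{m_g : g \in V \cup U\}$ and action $\ell m_g = m_{\ell \cdot g}$, where $m_\infty = 0$.  Give $m_g$ degree $0$ for $g \in V$ and degree $1$ for $g \in U$.
\end{defn}

In the language of \cite{ONe15}, $M$ is finely graded by the monoid module $T$, and is the quotient of a free module by a binomial submodule.  It is generated in degree $0$, since every unknown occurs in an equation.  Any product of two letters annihilates $M$, so $M$ is a $B$-module.

\begin{thm}\label{t:module}
There is a truncation $W$ with $\kk[W] \cong B \ltimes M(-1)$, and
$$\frac{1}{P_{\kk[W]}(s,t)} = H_{\kk[W]}(-st) - s^3t^4(1+s)\,\chi(s^2t^2).$$
\end{thm}

\begin{proof}
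Grade $G \oplus \ZZ$ by giving each $(\ell,0)$ degree $1$ and $(0,1)$ degree $4$.  Let $W$ consist of the elements $(g,0)$, where $g$ is a possibly empty sum of letters from distinct blocks, together with the elements $(-g,1)$ for $g \in V \cup U$.  The latter have degree $1$ for $g \in V$ and degree $2$ for $g \in U$.  Since $M$ is generated in degree $0$, the set $W$ lies in the monoid $Q$ generated by $W_1$.

Suppose $q + q' \in W$ for nonzero $q, q' \in Q$.  If the last coordinate of $q + q'$ is $0$, then $q$ and $q'$ are sums of letters, and they lie in $W$ by $(*)$.  Otherwise $q + q'$ has degree $2$, so $q, q' \in W_1$.  Hence $W$ is a truncation.  By $(*)$, the elements of $W$ with last coordinate $0$ span a copy of $B$ in $\kk[W]$.  Those with last coordinate $1$ span a square-zero ideal, which is isomorphic to $M(-1)$ via $(-g,1) \mapsto m_g$.

By Proposition~\ref{p:standard}(5) and Lemma~\ref{l:labels}, the complex computing $\Ext_B(M,\kk)$ is the map $A^U \to A^V$ given by the tagged system.  Put $z = st$, and let $K(z)$ be the Hilbert series of its kernel.  The kernel contributes $tK(z)$ to $P^B_M$, and the cokernel contributes $(|V| - |U|z)H_A(z) + zK(z)$.  Thus
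$$P^B_M = (|V| - |U|z)H_A(z) + t(1+s)K(z).$$
Since $P_B = H_A(z) = 1/H_B(-z)$, Proposition~\ref{p:standard}(3) gives
$$\frac{1}{P_{\kk[W]}} = H_B(-z) - |V|z + |U|z^2 - st^2(1+s)\frac{K(z)}{H_A(z)}.$$
The first three terms sum to $H_{\kk[W]}(-z)$, and Lemma~\ref{l:solve} evaluates the last.
\end{proof}

\section{From binomial modules to monomial curves}\label{s:curves}

The rings of Section~\ref{s:modules} are Artinian.  In this section, we replace an arbitrary truncation by a projective monomial curve (Theorem~\ref{t:curve}) and by a numerical semigroup (Proposition~\ref{p:numerical}).  For the curve, the idea is to adjoin so many variables that every monomial outside the truncation becomes a multiple of a single one of them.

Fix a truncation $W \subset Q \subset G$, let $\sigma$ be the largest degree of an element of $W$, and write $Q_{\le\sigma}$ for the finite set of elements of $Q$ of degree at most $\sigma$.

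\begin{lemma}\label{l:project}
There exist a homomorphism $v : G \to \ZZ$ and an integer $L$ such that $v$ is positive on $Q \setminus \{0\}$, $v$ is injective on $Q_{\le\sigma}$, and for $q \in Q$ we have $v(q) < L$ if and only if $q \in Q_{\le\sigma}$.
\end{lemma}

\begin{proof}
Choose a homomorphism $v_0$ that is injective on $Q_{\le\sigma}$, and an integer $c$ with $|v_0| \le c$ on $W_1$.  Let $v = v_0 + N\deg$ with $N > (2\sigma+1)c$.  Then $v$ maps the elements of $Q$ of degree $j$ into $[j(N-c), j(N+c)]$, and $j(N+c) < (j+1)(N-c)$ for $j \le \sigma$.  Take $L = \sigma(N+c) + 1$.
\end{proof}

\begin{defn}\label{d:curve}
With $v$ and $L$ as in Lemma~\ref{l:project}, set
$$\Sigma = v(Q \setminus W) \cup \{n \in \NN : n \ge L\} \qquad \text{and} \qquad C = \{0\} \cup v(W_1) \cup (\Sigma \cap [1,2L]).$$
\end{defn}

The set $\Sigma$ is disjoint from $v(W)$, and it is closed under adding elements of $\Sigma \cup v(Q)$.

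\begin{example}\label{e:curve}
For $W = \{0,1,2\} \subset \ZZ$, we have $\kk[W] = \kk[y]/\langle y^3 \rangle$.  We may take $v$ to be the identity and $L = 3$, which gives $C = \{0,1,3,4,5,6\}$.  The relation $y^3 = 0$ reappears as the minimal generator $x_1^3 - x_0^2x_3$ of the toric ideal of $R_C$.
\end{example}

\begin{thm}\label{t:curve}
The ring $R = R_C$ satisfies
$$\frac{1}{P_R} - H_R(-st) = \frac{1}{1+st}\left(\frac{1}{P_{\kk[W]}} - H_{\kk[W]}(-st)\right).$$
\end{thm}

\begin{proof}
Let $x_c \in R$ be the variable corresponding to $c \in C$, and set $\ol R = R/\langle x_0 \rangle$.  We first describe $\ol R$.  For $j \ge 1$, the set of sums of $j$ elements of $C$ is
$$jC = v(W_0 \cup \cdots \cup W_j) \cup (\Sigma \cap [1, 2jL]).$$
Indeed, the inclusion $\subset$ follows from the closure property of $\Sigma$.  The reverse inclusion holds because $C$ contains $0$ and all integers in $[L,2L]$, and the intervals $[iL, 2iL]$ for $1 \le i \le j$ cover $[L, 2jL]$.  The monomials $(j,n)$ with $n \in jC \setminus (j-1)C$ form a basis of $\ol R_j$.  They are of two kinds:
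$$n \in v(W_j), \qquad \text{or} \qquad n \in \Sigma \ \text{ and } \ 2(j-1)L < n \le 2jL.$$
A product of basis monomials is their sum if that sum is a basis monomial, and is zero otherwise.

The monomials of the second kind span an ideal $J$.  If $w, w' \in W$ and $w + w' \notin W$, then $v(w + w')$ lies in $\Sigma$ and is less than $2L$, so the corresponding product vanishes in $\ol R$.  Hence $1$ and the monomials of the first kind span a subalgebra isomorphic to $\kk[W]$, and
$$\ol R = \kk[W] \oplus J.$$

Next, we show that the subalgebra $E = \kk \oplus J$ is standard graded and Koszul.  Multiplication by $x_{2L}$ is injective on $E$, and it maps $E_j$ onto $E_{j+1}$ for $j \ge 2$.  So $\ol E = E/x_{2L}E$ vanishes in degrees $3$ and higher, and $\ol E_2$ has as a basis the monomials $(2, 2L + n)$ with $1 \le n < L$ and $n \notin \Sigma$.  Each of these equals $x_Lx_{L+n}$.  Thus $\ol E$ and $E$ are generated in degree $1$, and the maximal ideal $\mm$ of $\ol E$ satisfies $\mm^2 = x_L\mm$.  Also $x_L^2 = 0$, since $2L \in C$.

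We now follow an argument of Conca \cite{Con00}.  Let $\mathcal F$ consist of $0$ and all ideals of $\ol E$ generated by a set of variables that includes $x_L$.  If $I' \in \mathcal F$ is nonzero and $x$ is a variable outside $I'$, then $I' : x = \mm$, because $\mm^2 \subset I'$.  The ideal $0 : x_L$ is spanned by monomials and contains $x_L$, hence also $\mm^2$, so it belongs to $\mathcal F$.  By parts (6) and (2) of Proposition~\ref{p:standard}, $\ol E$ and $E$ are Koszul.

Finally, we compare $\ol R$ with the fiber product $\kk[W] \times_\kk E$.  Give $\ol R$ the increasing filtration whose $p$-th term is $J \oplus \kk[W]_{\le p}$ for $p \ge 0$.  This filtration is multiplicative, and since $J$ is an ideal, the associated graded algebra is $\kk[W] \times_\kk E$.  The dual of the bar complex of $\ol R$ is then a filtered differential graded algebra, finite dimensional in each internal degree.  It yields a multiplicative spectral sequence
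$$\Ext_{\kk[W] \times_\kk E}(\kk,\kk) \Longrightarrow \Ext_{\ol R}(\kk,\kk)$$
whose differentials preserve internal degree.  By Proposition~\ref{p:standard}(4) and the Koszul property of $E$, the first page is generated as an algebra by the image of $\Ext_{\kk[W]}(\kk,\kk)$ and by classes of homological and internal degree $1$.

The latter classes are permanent cycles, because the complex vanishes in homological degree $2$ and internal degree $1$.  For the former, filter $\kk[W]$ by degree.  The projection $\ol R \to \kk[W]$ is a homomorphism of filtered algebras, and it induces the projection of the fiber product onto $\kk[W]$.  The spectral sequence of $\kk[W]$ has no nonzero differentials, since its filtration comes from a grading.  By naturality, the image of $\Ext_{\kk[W]}(\kk,\kk)$ also consists of permanent cycles.  The spectral sequence therefore degenerates, and
$$\frac{1}{P_{\ol R}} = \frac{1}{P_{\kk[W]}} + H_E(-st) - 1.$$
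Subtract $H_{\ol R}(-st) = H_{\kk[W]}(-st) + H_E(-st) - 1$ and divide by $1 + st$.  Since $x_0$ is a nonzerodivisor on $R$, Proposition~\ref{p:standard}(2) gives the theorem.
\end{proof}

\begin{prop}\label{p:numerical}
There is a numerical semigroup $\Gamma$ such that
$$\frac{1+s}{P_{\kk[[\Gamma]]}(s)} = \frac{1}{P_{\kk[W]}(s,1)} - (L - |W|)s.$$
\end{prop}

\begin{proof}
For $0 \le i < L$, set $d(i) = \deg q$ if $i = v(q)$ for some $q \in Q_{\le\sigma}$, and $d(i) = \sigma + 1$ otherwise.  Define
$$f(i) = \begin{cases} (\sigma+1)\,d(i) & \text{if } i \in v(W), \\ \sigma\, d(i) + 1 & \text{otherwise.} \end{cases}$$
Then $f(0) = 0$, and $\sigma d(i) + 1 \le f(i) \le \sigma(\sigma+1) + 1$ for $i \ne 0$.  We claim that for nonzero $i$ and $i'$,
$$f(i) + f(i') \ge f\big((i + i') \bmod L\big),$$
with equality exactly when $i = v(q)$ and $i' = v(q')$ for some $q, q' \in Q$ with $q + q' \in W$.  If $d(i) + d(i') > \sigma$, then the left side is at least $\sigma(\sigma+1) + 2$, and the inequality is strict.  Otherwise $i = v(q)$ and $i' = v(q')$ with $q + q' \in Q_{\le\sigma}$, and $i + i' < L$.  If $q + q' \in W$, then $q, q' \in W$ and equality holds.  If not, the left side is at least $\sigma d(i + i') + 2$ and the right side is $\sigma d(i+i') + 1$.  This proves the claim.

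It follows that $\Gamma = \{i + nL : 0 \le i < L,\ n \ge f(i)\}$ is a numerical semigroup with least positive element $L$.  The quotient of $\kk[[\Gamma]]$ by the monomial of degree $L$ has as a basis the monomials of degrees $i + f(i)L$.  By the claim, this quotient is the fiber product of $\kk[W]$ with a local ring whose maximal ideal has square zero and dimension $L - |W|$.  The latter ring has Poincar\'e series $1/(1 - (L - |W|)s)$.  Now apply parts (4) and (2) of Proposition~\ref{p:standard}.
\end{proof}

Combining the constructions gives our main result.

\begin{thm}\label{t:main}
There is an algorithm that, given a system $\Phi$, produces a finite set $C \subset \NN$, a numerical semigroup $\Gamma$, and a polynomial $p \in \ZZ[s]$ such that, over every field,
\begin{align*}
\frac{1}{P_{R_C}(s,t)} &= H_{R_C}(-st) - \frac{s^3t^4(1+s)}{1+st}\,\chi_\Phi(s^2t^2), \\
\frac{1}{P_{\kk[[\Gamma]]}(s)} &= \frac{p(s)}{1+s} - s^3\chi_\Phi(s^2).
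\end{align*}
The toric ideal of $R_C$ is generated by quadrics, and $R_C$ is Koszul over $\kk$ if and only if $\Phi$ is injective over $\kk$.
\end{thm}

\begin{proof}
Lemma~\ref{l:elementary} and Theorem~\ref{t:module} produce a truncation $W$.  Applying Theorem~\ref{t:curve} and Proposition~\ref{p:numerical} to $W$ gives the two formulas, with $p(s) = H_{\kk[W]}(-s) - (L - |W|)s$.  By the first formula, $P_{R_C}$ agrees modulo $s^3$ with a series in $st$.  So $\Tor_2^{R_C}(\kk,\kk)$ is concentrated in degree $2$, and the toric ideal is generated by quadrics.  Moreover, $P_{R_C}$ is a series in $st$ if and only if $\chi_\Phi = 0$.
\end{proof}

\section{The Koszul property of toric rings}\label{s:koszul}

In this section, we apply Theorem~\ref{t:main} to systems that simulate computations.

A \emph{counter machine} has finitely many states and finitely many counters with values in $\NN$.  One state is initial and one is halting.  Leaving each non-halting state, there is either a single transition that increments some counter, or a pair of transitions for some counter, one that decrements it if it is positive and one that applies if it is zero.  No transition leaves the halting state.  The input is placed in counter $2$, the other counters start at zero, and the output is read from counter $1$ upon halting.  These machines compute all partial recursive functions \cite[Chapter~11]{Min67}.  So from a program enumerating a set $\Omega \subset \NN$, one can construct a counter machine whose set of outputs is $\Omega$.

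The system below records the history of the computation, a device due to Bennett \cite{Ben73}.

\begin{lemma}\label{l:machine}
From a counter machine with set of outputs $\Omega$, one can construct a system that is injective over $\kk$ if and only if no element of $\Omega$ is zero in $\kk$.
\end{lemma}

\begin{proof}
Add a transition $\tau_0$ that enters the initial state and leaves no state.  The alphabet has a block $\{x_i, y_i\}$ for each counter $i$, a block $\{h\}$, and a \emph{history} block whose letters are the transitions.  Attach monomials to each transition $\tau \ne \tau_0$ by
$$(a_\tau, b_\tau) = \begin{cases}
(h^2,\ \tau x_i) & \text{if $\tau$ increments counter $i$,} \\
(x_i,\ \tau) & \text{if $\tau$ decrements counter $i$,} \\
(hy_i,\ \tau y_i) & \text{if $\tau$ applies when counter $i$ is zero,}
\end{cases}$$
and set $b_{\tau_0} = \tau_0\prod_{i \ne 2} y_i$.  There is one unknown $\delta_\tau$ for each transition, and there are two further unknowns $\epsilon$ and $\theta$.  Each state $q$ contributes one equation:
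\begin{equation}\label{eq:flow}
\sum_{\tau \text{ enters } q} b_\tau\delta_\tau = \begin{cases}
\sum_{\tau \text{ leaves } q} a_\tau\delta_\tau & \text{if $q$ is not halting,} \\
y_1\epsilon + (x_1 - h)^2\theta & \text{if $q$ is halting.}
\end{cases}
\end{equation}
This is a system with all $d'_i = 0$, because $a_\tau$ and $b_\tau$ have the same degree.

Form a directed graph whose vertices are the pairs $(q,w)$ of a state and a monomial.  For each monomial $w$ and each transition $\tau$ from $q$ to $q'$, draw an arc from $(q, a_\tau w)$ to $(q', b_\tau w)$.  For $\tau = \tau_0$, this arc has a head but no tail.  Weight each arc by the coefficient of $w$ in $\delta_\tau$.

At most one arc leaves each vertex, since the machine is deterministic.  At most one arc enters each vertex, since the first letter of the history word determines $\tau$.  Arcs between vertices preserve degree and lengthen the history word, so the graph is a disjoint union of finite paths.  Call a path \emph{complete} if it begins with a $\tau_0$-arc and ends in the halting state.  The equations \eqref{eq:flow} for the non-halting states say exactly that the weights are constant along each complete path and vanish on all other paths.

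Read the value of counter $i$ at a vertex as the number of letters $x_i$ at the start of the word in block $\{x_i, y_i\}$.  Each complete path $\pi$ then follows a halting run of the machine.  Its final monomial is $x_1^{n_\pi}w_\pi$, where $n_\pi \in \Omega$ and $w_\pi \in y_1F$.  Conversely, the halting run on an input $m$ is followed by the complete path that starts at the monomial $b_{\tau_0}x_2^my_2h^N$, for $N$ large.  Writing $\lambda_\pi$ for the weight on $\pi$, the remaining equation is
\begin{equation}\label{eq:halt}
\sum_\pi \lambda_\pi x_1^{n_\pi}w_\pi = y_1\epsilon + (x_1 - h)^2\theta.
\end{equation}

Suppose $n \in \Omega$ is zero in $\kk$, and choose $\pi$ with $n_\pi = n$.  Then $(x_1 - h)^2$ divides $x_1^n - h^n$ in $\kk[x_1,h]$, and $h^nw_\pi \in y_1F$.  So \eqref{eq:halt} has a solution in which $\lambda_\pi = 1$ and all other weights vanish, and the system is not injective.

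Now suppose no element of $\Omega$ is zero in $\kk$.  Define a linear map $\partial : F \to F$ by $\partial(x_1^nw) = nh^{n-1}w$ for monomials $w \notin x_1F$.  This map differentiates with respect to the leading power of $x_1$ and then substitutes $x_1 = h$, so it annihilates the right side of \eqref{eq:halt}.  Hence
$$\sum_\pi \lambda_\pi n_\pi h^{n_\pi - 1}w_\pi = 0.$$
The history word of $w_\pi$, read as far as the first $\tau_0$, lists the transitions of $\pi$ and so determines $n_\pi$.  The monomial $h^{n_\pi - 1}w_\pi$ therefore determines the final vertex of $\pi$, and with it $\pi$ itself.  Since each $n_\pi$ is nonzero in $\kk$, every $\lambda_\pi$ vanishes.  Finally, if $\theta \ne 0$, then $(x_1 - h)^2\theta$ involves a monomial in $x_1^2F$, whereas $y_1\epsilon$ does not.  So $\theta = \epsilon = 0$.
\end{proof}

\begin{thm}\label{t:koszul}
There is an algorithm that, given a program enumerating a set $\Omega \subset \NN$, produces a finite set $C \subset \NN$ such that, for every field $\kk$, the ring $R_C$ is defined by quadrics, and is Koszul if and only if no element of $\Omega$ is zero in $\kk$.
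\end{thm}

\begin{proof}
Apply Theorem~\ref{t:main} to the system of Lemma~\ref{l:machine}.
\end{proof}

For any standard graded toric ring $R$, the space $\Tor_i^R(\kk,\kk)_j$ is computed by the degree $j$ part of the bar complex.  That part is obtained by tensoring with $\kk$ an explicit finite complex of free abelian groups.  This observation supplies the upper bounds in the next two corollaries.

\begin{cor}\label{c:undecidable}
Fix any field.  No algorithm decides, given a finite set $C \subset \NN$, whether $R_C$ is Koszul.  More precisely, this problem is many-one equivalent to the complement of the halting problem.
\end{cor}

\begin{proof}
Given a program, let $\Omega$ be $\{0\}$ if it halts and empty otherwise, and apply Theorem~\ref{t:koszul}.  In the other direction, a search for $i \ne j$ with $\Tor_i^{R_C}(\kk,\kk)_j \ne 0$ halts exactly when $R_C$ is not Koszul.
\end{proof}

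\begin{cor}\label{c:char}
For a set $\Omega$ of characteristics (primes or zero), the following are equivalent.
\begin{enumerate}
\item Some standard graded toric ring fails to be Koszul over exactly the fields whose characteristic lies in $\Omega$.
\item Some ring $R_C$ has this property.
\item Either $\Omega$ contains every characteristic, or $\Omega$ is a recursively enumerable set of primes.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem~\ref{t:koszul} gives $(3) \Rightarrow (2)$, and $(2) \Rightarrow (1)$ is trivial.  Assume (1).  By the universal coefficient theorem, a Tor group that is nonzero in characteristic zero is nonzero in every characteristic.  So if $0 \in \Omega$, then $\Omega$ contains every characteristic.  Otherwise, we enumerate $\Omega$ by searching over all primes and all pairs $i \ne j$.
\end{proof}

\begin{remark}\label{r:bound}
Fix a field.  There are finitely many quadratic toric ideals in $n$ variables.  So there is a least integer $b(n)$ such that each of their quotient rings is Koszul as soon as the resolution of $\kk$ is linear for $b(n)$ steps.  By Corollary~\ref{c:undecidable}, no computable function bounds $b(n)$.
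\end{remark}

\begin{example}\label{e:charzero}
Taking $\Omega$ to be the set of all primes gives a monomial curve that is Koszul in characteristic zero and in no other.  Every interval in its monoid is Cohen--Macaulay over $\QQ$, but they are not all shellable.  Its ideal over $\mathbb C$ has no quadratic Gr\"obner basis in any system of linear coordinates, since such a basis would specialize to one over some finite field.
\end{example}

\section{Poincar\'e series of numerical semigroup rings}\label{s:poincare}

Section~\ref{s:koszul} used only whether the defect vanishes.  In this section, we use its value to show that the irrational examples of \cite{RS98,FR00,LLR15} reflect a general phenomenon.

\begin{thm}\label{t:hilbert}
Let $\Lambda = \ZZ\langle x_1, \ldots, x_n \rangle/\langle f_1, \ldots, f_r \rangle$, where each $x_i$ has degree $1$ and each $f_j$ is homogeneous of positive degree.  One can construct a numerical semigroup $\Gamma$ and a rational function $\rho \in \QQ(s)$ such that, for every field $\kk$,
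$$\frac{1}{P_{\kk[[\Gamma]]}(s)} = \rho(s) - s^3(1 - ns^2)^2H_{\Lambda \otimes \kk}(s^2).$$
\end{thm}

\begin{proof}
Take the alphabet with blocks $\{x_1, \ldots, x_n\}$ and $\{y_1, \ldots, y_n\}$.  Make the free algebra $\kk\langle x_1, \ldots, x_n \rangle$ a right $F$-module by letting $x_i$ act as right multiplication by $x_i$, and $y_i$ as left multiplication by $x_i$.  This module is generated by $1$, which is annihilated by each $x_i - y_i$.  The quotient $F/\sum_i (x_i - y_i)F$ is spanned by words in the $x_i$, since the congruence $y_iw \equiv x_iw$ lowers the degree in the second block.  Hence this quotient is isomorphic to the free algebra, and its submodules are the two-sided ideals.

It follows that the one-row system $\Phi = (x_1 - y_1, \ldots, x_n - y_n, f_1, \ldots, f_r)$ has cokernel $\Lambda \otimes \kk$.  Since $H_F(z) = (1 - nz)^{-2}$, counting dimensions gives
$$\chi_\Phi(z) = (1 - nz)^2H_{\Lambda \otimes \kk}(z) - 1 + nz + \sum_j z^{\deg f_j}.$$
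Now apply Theorem~\ref{t:main}.
\end{proof}

\begin{remark}\label{r:ag}
Anick and Gulliksen showed that Poincar\'e series of local rings and Hilbert series of finitely presented graded algebras are rationally related \cite{AG85}.  Over a prime field, Theorem~\ref{t:hilbert} adds numerical semigroup rings to their list, at the cost of the substitution $s \mapsto s^2$.
\end{remark}

\begin{cor}\label{c:rational}
No algorithm decides, given a numerical semigroup $\Gamma$, whether $\QQ[[\Gamma]]$ has a rational Poincar\'e series.
\end{cor}

\begin{proof}
By Theorem~\ref{t:main}, such an algorithm would decide whether the defect of a given system over $\QQ$ is rational.  Some finitely presented graded $\QQ$-algebra generated in degree $1$ has an irrational Hilbert series \cite{Ani82}, so the proof of Theorem~\ref{t:hilbert} gives a system $\Psi$ with irrational defect.

Let $\Phi$ be any system, on an alphabet disjoint from that of $\Psi$.  Over the union of the two alphabets, the system $(\Phi \otimes 1, 1 \otimes \Psi)$ has kernel $\ker\Phi \otimes \ker\Psi$, and hence has defect $\chi_\Phi\chi_\Psi$.  The series $\chi_\Phi$ and $\chi_\Phi\chi_\Psi$ are both rational if and only if $\chi_\Phi = 0$.  We could therefore decide whether $\Phi$ is injective over $\QQ$, and by Lemma~\ref{l:machine} this would solve the halting problem.
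\end{proof}

\section{Resolutions over the polynomial ring}\label{s:finite}

Over an algebraically closed field, the associated primes of a binomial ideal $I$ in a polynomial ring $S$ are binomial \cite{ES96}.  Equivalently, the components of codimension $i$ in the support of $\Ext^i_S(S/I,S)$ are binomial varieties, and these are the components located by mesoprimary decomposition.  In this section, we show that no such restriction applies to components of higher codimension.

\begin{thm}\label{t:ext}
Let $N$ be a finitely generated module over $S_0 = \kk[t_1, \ldots, t_r]$.  There exist a polynomial ring $S$ over $S_0$ and a binomial ideal $I \subset S$, all of whose minimal primes have the same codimension $c$, such that
$$\Ext^{c+1}_S(S/I,S) \cong N \qquad \text{and} \qquad \Ext^i_S(S/I,S) = 0 \ \text{ for } i > c+1,$$
where the isomorphism is one of $S_0$-modules.  The non-Cohen--Macaulay locus of $S/I$ is the support of $N$, placed in the subspace where the new variables vanish.
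\end{thm}

\begin{proof}
Present $N$ by generators $\nu_1, \ldots, \nu_a$ and relations $\sum_i \mu_{ji}\nu_i$ for $1 \le j \le b$, with $b \ge 1$.  We may assume each $\mu_{ji}$ is a scalar multiple of a monomial: a summand $(\mu + \mu')\nu$ can be replaced by $\mu\nu + \mu'\nu'$ after adding a generator $\nu'$ and the relation $\nu - \nu'$.  Let $S = S_0[e_1, \ldots, e_a, f_1, \ldots, f_b, y_1, \ldots, y_b]$ and
$$I = \langle y_jy_l,\ y_lf_j : j \ne l \rangle + \langle y_je_i - \mu_{ji}f_j : \text{all } i, j \rangle + \langle e_1, \ldots, e_a, f_1, \ldots, f_b \rangle^2.$$
Then $S/I = D \ltimes M$, where $D = S_0[y_1, \ldots, y_b]/\langle y_jy_l : j \ne l \rangle$ and $M$ is the $D$-module with generators $e_i, f_j$ and the displayed linear relations.  The elements $e_i$ and $y_j^nf_j$ for $n \ge 0$ span $M$ over $S_0$.  They form a basis, because the relations define a $D$-module structure on the free $S_0$-module on these symbols.

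Let $y = y_1 + \cdots + y_b$ and $S_1 = S_0[y]$.  Over $S_1$, the ring $D$ is free with basis $1, y_2, \ldots, y_b$.  Comparing $S_0$-bases shows that $M$ has the free resolution
$$0 \to S_1^a \to S_1^{a+b} \to M \to 0$$
with relations $ye_i - \sum_j \mu_{ji}f_j$.  Dualizing gives
$$\Ext^1_{S_1}(S/I,S_1) \cong S_1^a \big/ \big\langle y\nu_i,\ \textstyle\sum_i \mu_{ji}\nu_i \big\rangle \cong N,$$
and the higher Ext modules vanish.

Now $S$ is a polynomial ring over $S_1$ in $c = a + 2b - 1$ variables, and $S/I$ is finite over $S_1$.  Duality for finite maps gives $\Ext^{c+i}_S(S/I,S) \cong \Ext^i_{S_1}(S/I,S_1)$ as $S_1$-modules.  The variety of $I$ is the product of $\kk^r$ with $b$ coordinate axes, so each of its components has codimension $c$.  The non-Cohen--Macaulay locus is therefore the support of $\Ext^{c+1}_S(S/I,S)$.  This module is annihilated by $I + \langle y \rangle$, an ideal whose radical contains all of the new variables.
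\end{proof}

\begin{remark}\label{r:normal}
The projective curves of Theorem~\ref{t:main} are not arithmetically Cohen--Macaulay: in the proof of Theorem~\ref{t:curve}, the parameter $x_{2L}$ annihilates the monomials of $\ol R$ coming from $W_2$.  In particular, our methods say nothing about normal toric rings.  We close with that case.
\end{remark}

\begin{prob}\label{pr:normal}
Determine whether the Koszul property is decidable for the toric rings of normal lattice polytopes.
\end{prob}

\begin{thebibliography}{CTV01}

\bibitem[Ani82]{Ani82}
D.~Anick, \emph{A counterexample to a conjecture of Serre}, Ann. of Math. (2) \textbf{115} (1982), 1--33.

\bibitem[Ani85]{Ani85}
D.~Anick, \emph{Diophantine equations, Hilbert series, and undecidable spaces}, Ann. of Math. (2) \textbf{122} (1985), 87--112.

\bibitem[AG85]{AG85}
D.~Anick and T.~Gulliksen, \emph{Rational dependence among Hilbert and Poincar\'e series}, J. Pure Appl. Algebra \textbf{38} (1985), 135--157.

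\bibitem[Avr98]{Avr98}
L.~Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem[Bac82]{Bac82}
J.~Backelin, \emph{Les anneaux locaux \`a relations monomiales ont des s\'eries de Poincar\'e--Betti rationnelles}, C. R. Acad. Sci. Paris \textbf{295} (1982), 607--610.

\bibitem[Ben73]{Ben73}
C.~Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

\bibitem[Ber06]{Ber06}
A.~Berglund, \emph{Poincar\'e series of monomial rings}, J. Algebra \textbf{295} (2006), 211--230.

\bibitem[Con00]{Con00}
A.~Conca, \emph{Gr\"obner bases for spaces of quadrics of low codimension}, Adv. in Appl. Math. \textbf{24} (2000), 111--124.

\bibitem[CTV01]{CTV01}
A.~Conca, N.~V.~Trung, and G.~Valla, \emph{Koszul property for points in projective spaces}, Math. Scand. \textbf{89} (2001), 201--216.

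\bibitem[ES96]{ES96}
D.~Eisenbud and B.~Sturmfels, \emph{Binomial ideals}, Duke Math. J. \textbf{84} (1996), 1--45.

\bibitem[Fr\"o75]{Fro75}
R.~Fr\"oberg, \emph{Determination of a class of Poincar\'e series}, Math. Scand. \textbf{37} (1975), 29--39.

\bibitem[FR00]{FR00}
R.~Fr\"oberg and J.-E.~Roos, \emph{An affine monomial curve with irrational Poincar\'e--Betti series}, J. Pure Appl. Algebra \textbf{152} (2000), 89--92.

\bibitem[Gul72]{Gul72}
T.~Gulliksen, \emph{Massey operations and the Poincar\'e series of certain local rings}, J. Algebra \textbf{22} (1972), 223--232.

\bibitem[KM14]{KM14}
T.~Kahle and E.~Miller, \emph{Decompositions of commutative monoid congruences and binomial ideals}, Algebra Number Theory \textbf{8} (2014), 1297--1364.

\bibitem[LS85]{LS85}
O.~Laudal and A.~Sletsj{\o}e, \emph{Betti numbers of monoid algebras. Applications to 2-dimensional torus embeddings}, Math. Scand. \textbf{56} (1985), 145--162.

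\bibitem[LLR15]{LLR15}
C.~L\"ofwall, S.~Lundqvist, and J.-E.~Roos, \emph{A Gorenstein numerical semigroup ring having a transcendental series of Betti numbers}, J. Pure Appl. Algebra \textbf{219} (2015), 591--621.

\bibitem[LR80]{LR80}
C.~L\"ofwall and J.-E.~Roos, \emph{Cohomologie des alg\`ebres de Lie gradu\'ees et s\'eries de Poincar\'e--Betti non rationnelles}, C. R. Acad. Sci. Paris \textbf{290} (1980), A733--A736.

\bibitem[MY22]{MY22}
L.~Matusevich and B.~Yu, \emph{Graded local cohomology of modules over semigroup rings}, arXiv:2211.10577.

\bibitem[Min67]{Min67}
M.~Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[OH99]{OH99}
H.~Ohsugi and T.~Hibi, \emph{Toric ideals generated by quadratic binomials}, J. Algebra \textbf{218} (1999), 509--527.

\bibitem[ONe15]{ONe15}
C.~O'Neill, \emph{Mesoprimary decomposition of binomial submodules}, arXiv:1511.00161.

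\bibitem[PRS98]{PRS98}
I.~Peeva, V.~Reiner, and B.~Sturmfels, \emph{How to shell a monoid}, Math. Ann. \textbf{310} (1998), 379--393.

\bibitem[PP05]{PP05}
A.~Polishchuk and L.~Positselski, \emph{Quadratic algebras}, University Lecture Series 37, Amer. Math. Soc., 2005.

\bibitem[Roo93]{Roo93}
J.-E.~Roos, \emph{Commutative non-Koszul algebras having a linear resolution of arbitrarily high order. Applications to torsion in loop space homology}, C. R. Acad. Sci. Paris \textbf{316} (1993), 1123--1128.

\bibitem[RS98]{RS98}
J.-E.~Roos and B.~Sturmfels, \emph{A toric ring with irrational Poincar\'e--Betti series}, C. R. Acad. Sci. Paris \textbf{326} (1998), 141--146.

\end{thebibliography}

\end{document}
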